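# Selmer classes of Hecke characters and cycles on powers of a CM elliptic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an elliptic curve with complex multiplication by $K$, and let $p\nmid 6h_K$ split in $K$. Consider a self-dual Hecke character of $K$ of weight $2j+1\ge3$ and root number $-1$. We prove that if its Bloch–Kato Selmer group has dimension at most one, then this group is a line spanned by Abel–Jacobi classes of cycles on the abelian variety $A^{2j+1}$. The cycles are images of special cycles on a unitary Shimura variety under correspondences defined by theta one-forms. We detect them by a reciprocity law at one auxiliary prime, which imposes no condition on ramification. For $A/\mathbb Q$, the Abel–Jacobi map onto the Selmer group of the $(2j+1)$-st power of its Hecke character is consequently surjective for all but finitely many $j$.

## 1. Introduction

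For an elliptic curve $A/\mathbb Q$ with Hecke character $\psi$, the group $H^{2j+1}(A^{2j+1})$ contains a plane of Hodge type $(2j+1,0)+(0,2j+1)$ whose $L$-function is that of $\psi^{2j+1}$. Its root number is $-1$ for half of all $j$. The conjectures of Beilinson, Bloch and Kato then predict a homologically trivial cycle of codimension $j+1$ on $A^{2j+1}$ with nonzero Abel–Jacobi class in this plane [Bl], [BK]. For $j=1$ the prediction was studied by Bloch, using the Fermat quartic, and by Schoen, using an elliptic modular threefold [Bl], [Sc]. We construct such cycles in every codimension.

Earlier constructions in higher weight live on other varieties. Bertolini, Darmon and Prasanna found non-torsion cycles for these $L$-functions on products of Kuga–Sato varieties with powers of $A$ [BDP2]. Moving them to $A^{2j+1}$ requires a case of the Tate conjecture that is known only in isolated low weights [BDP1], [Sc], [CT]. Li and Liu obtained nonzero special cycles on unitary Shimura varieties from a complex derivative, and Disegni and Liu obtained nonzero Selmer classes from a $p$-adic derivative [LL], [DL]. Both results restrict the ramification, and the second requires $p$ to exceed the rank. We know of no earlier construction on $A^{2j+1}$ itself that works for unbounded $j$.

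Let $K$ be any imaginary quadratic field, let $A$ have complex multiplication by $K$, and let $p\nmid6h_K$ split in $K$. Our main result, Theorem 3.8, concerns a self-dual Hecke character $\chi$ of weight $2j+1\ge3$ and root number $-1$. If $\dim H^1_f(K,V_\chi)\le1$, then this group is a line spanned by classes of cycles on $A^{2j+1}$. Neither the Tate conjecture nor the nondegeneracy of a height pairing is assumed.

The rank hypothesis holds for almost all members of an anticyclotomic family. For $A/\mathbb Q$, Theorem 4.1 therefore gives the surjectivity of the Abel–Jacobi map predicted by Bloch and Kato for all but finitely many $j$. The cokernel for $\operatorname{Sym}^{2m+1}H^1(A)$ is then bounded independently of $m$. Over $\overline{\mathbb Q}$, the extreme plane detects a subgroup of infinite rank in the Griffiths group for every $A$ and every $j\ge1$.

The geometric step places $\chi$ in the extreme Hodge summand of a compact ball quotient of dimension $2j+1$. We show that the relevant holomorphic top forms are sums of wedge products of theta one-forms. These one-forms come from $A$, by Liu's description of the Albanese variety [Li2]. Wedge products of theta one-forms on surfaces are used to construct cycles on CM abelian varieties in [O1]. Once the correspondences are nonzero on holomorphic forms, transposition and the Hodge–Riemann relations split off the summand, as in [CT, Lemma 3.2].

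The arithmetic step shows that some special cycle has a nonzero class. Otherwise, pairs of special cycles define Kummer classes whose valuations are given by the theorem of Li and Zhang [LZ]. We apply global reciprocity with a character that is ramified at one auxiliary prime and trivial at every bad place. This forces a tame derivative of central values to vanish, contradicting the Euler system of elliptic units. The comparison with Eisenstein series follows the plan of [LL], [DL]. The local norm argument goes back to Perrin-Riou [PR], and norm relations for special cycles appear in [Di]. Tame derivatives are those of Mazur–Tate and Kurihara [MT], [Ku]; tame deformations are also used in [O2].

Section 2 fixes normalizations and states the results we quote. Section 3 constructs the cycles and proves the main theorem. Section 4 treats the powers of a fixed elliptic curve, and Section 5 records what remains open. Appendix A contains two local computations.

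## 2. Preliminaries and normalizations

Fix $K\subset\overline{\mathbb Q}\subset\mathbb C$, a split prime $p\nmid6h_K$, and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. Every complex constant thus has a $p$-adic absolute value. For $j\ge1$ put
$$d=2j+1,\qquad r=j+1,\qquad n=2r=d+1.$$

### 2.1. Hecke characters, Selmer groups and cycles

Hecke characters are unitary. We call $\chi$ *self-dual* if its restriction to $\mathbb A_{\mathbb Q}^\times$ is the quadratic character of $K$. Then $\chi^c=\chi^{-1}$ and $\chi_\infty(z)=(z/|z|)^k$ for an odd integer $k$, the *exponent*. The weight of $\chi$ is $|k|$.

Let $V_\chi$ be the $p$-adic Galois character for which geometric Frobenius at $\mathfrak q$ acts on $V_\chi^*(1)=V_{\chi^c}$ by $\chi(\mathfrak q)N\mathfrak q^{-1/2}$. It is pure of weight $-1$, so its local cohomology vanishes away from $p$. At each prime above $p$ its local cohomology is a line in degree one. The subspace $H^1_f=H^1_g$ is zero at one prime $\mathfrak p$, determined by the sign of $k$, and is the whole line at $\overline{\mathfrak p}$. Hence
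$$H^1_f(K,V_\chi)=\ker\bigl(H^1(K,V_\chi)\to H^1(K_{\mathfrak p},V_\chi)\bigr).$$
Complex conjugation identifies this group with $H^1_f(K,V_{\chi^c})$.

The root number $\varepsilon(\chi)$ is a product of local signs at the nonsplit places. Up to signs independent of $\chi$, the archimedean factor is $\operatorname{sgn}k$, and the factor at an odd inert prime is $(-1)^a$, where $a$ is the conductor exponent [GGP, Propositions 2.1 and 3.1].

Let $\Gamma$ be the Galois group of the anticyclotomic $\mathbb Z_p$-extension. A *$\Gamma$-character* is a Hecke character whose $p$-adic avatar factors through $\Gamma$. There is one of exponent two, and all are trivial at the nonsplit finite places. Twisting by a $\Gamma$-character therefore changes $\varepsilon(\chi)$ exactly when it changes the sign of the exponent.

Fix $A/\overline{\mathbb Q}$ with complex multiplication by $K$. Let $N_j\subset H^d(A^d,\mathbb Q_p(r))$ be the plane of types $(d,0)+(0,d)$ before twisting. It is cut out by endomorphisms of $A^d$. Abel–Jacobi classes are de Rham at $p$. Their $N_j$-components vanish on algebraically trivial cycles, because $d\ge3$ and $H^1$ of a curve has level one.

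**Definition 2.1.** A class in $H^1(k,V)$, with $k$ a number field, is *elliptic* if its restriction to some finite extension $k'$ is a linear combination of classes $f_*\mathrm{AJ}(Z)_{N_j}$. Here $Z$ is a homologically trivial cycle of codimension $r$ on $A^d_{k'}$, and $f\colon N_j\to V$ is $G_{k'}$-equivariant.

Elliptic classes are preserved by equivariant maps. They are preserved by complex conjugation, since the conjugates of $A$ are isogenous to $A$.

### 2.2. Elliptic units

Let $M\subset V_\chi$ be a lattice over a $p$-adic integer ring $\mathcal O$. Put $\Lambda=\mathcal O[[\Gamma]]=\mathcal O[[t]]$, $R=\Lambda_{(t)}$, $\mathbf M=M\otimes\Lambda$ and $\mathbf M^*=\operatorname{Hom}_\Lambda(\mathbf M,\Lambda(1))$.

Twisted elliptic units form an Euler system $(z_{K'})$ for $M$ [Ru2, §3.3 and Chapter 6]. Let $\Sigma$ be its conjugation-stable finite set of excluded primes, which contains those dividing $p$ and the conductor. Write $H^i(\mathbf M)=H^i(\mathcal O_K[1/\Sigma],\mathbf M)$. The anticyclotomic class $\mathbf z\in H^1(\mathbf M)$ specializes to the classes $z_K$ for the twists of $\chi$ by $\Gamma$-characters. A superscript $\mathfrak q$ on an $L$-function omits the Euler factor at $\mathfrak q$.

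**Theorem 2.2.**

1. There is a nonzero linear form $\beta$ on $H^1(K_{\mathfrak p},V_\chi)$ with $\beta(\operatorname{loc}_{\mathfrak p}z_K)=L(\frac12,\chi)$ and with the following property. If $K'/K$ is abelian of prime conductor $\mathfrak q\notin\Sigma$, and $\Sigma$ splits completely in $K'$, then every character $\xi$ of $\operatorname{Gal}(K'/K)$ satisfies
$$\sum_\sigma\xi(\sigma)\,\beta(\operatorname{loc}_{\mathfrak p}\sigma z_{K'})=L^{\mathfrak q}(\tfrac12,\chi\xi).$$
2. If $\mathbf z$ is not torsion, then $H^1(\mathbf M)_R$ is free of rank one, and $H^1(\mathbf M)_R/R\mathbf z$ and $H^2(\mathbf M)_R$ have the same finite length.
3. If $\varepsilon(\chi)=1$, then $L(\frac12,\chi\nu)\ne0$ for all but finitely many $\Gamma$-characters $\nu$ of finite order.

Part (1) is the explicit reciprocity law [dS, II.4.14]. The periods, the Gauss sum and the factors at $\Sigma$ are nonzero and independent of $\xi$, and we absorb them in $\beta$. Part (2) is the two-variable main conjecture [Ru1], [JK], in its determinant form, after base change to $R$. Part (3) follows from the finiteness of the anticyclotomic $\mu$-invariant [Fi], [Hs, Theorem A], after twisting to weight one by a $\Gamma$-character.

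**Proposition 2.3.** Let $\chi$ be self-dual.

1. If $L(\frac12,\chi)\ne0$, then $H^1_f(K,V_\chi)=0$.
2. Among the $\Gamma$-characters $\nu$ that preserve the sign of the exponent, all but finitely many satisfy $\dim H^1_f(K,V_{\chi\nu})=(1-\varepsilon(\chi))/2$.
3. Suppose $\varepsilon(\chi)=-1$ and $\dim H^1_f(K,V_\chi)\le1$. Then the dimension is one. Moreover, there are $e\ge0$, $b\in\Lambda$, $\mathbf x\in H^1(\mathbf M)$, $\mathbf y\in H^1(\mathbf M^*)$ and $\mathbf u\in H^1(K_{\mathfrak p},\mathbf M^*)$ such that
$$b\mathbf z=t^e\mathbf x,\qquad \operatorname{loc}_{\mathfrak p}\mathbf y=t^e\mathbf u,\qquad \operatorname{loc}_v\mathbf y=0\quad(v\in\Sigma\setminus\{\mathfrak p\}).$$
Their specializations $b(0),x,y,u$ at $t=0$ are nonzero after inverting $p$.

*Proof.* In (1), $\operatorname{loc}_{\mathfrak p}z_K\ne0$. Theorem 2.2(2) gives $H^2(\mathbf M)_R=0$, so $z_K$ spans $H^1(K,V_\chi)$, and the Selmer group vanishes.

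Let $\mathcal C$ be the mapping fibre of $R\Gamma(\mathcal O_K[1/\Sigma],\mathbf M)\to R\Gamma(K_{\mathfrak p},\mathbf M)$. Its specialization at a character as in (2) has first cohomology $H^1_f(K,V_{\chi\nu})$. By Poitou–Tate duality and conjugation, its second cohomology has the same dimension and there is no other cohomology.

If $\varepsilon(\chi)=1$, Theorem 2.2(1) and (3) show that $\operatorname{loc}_{\mathfrak p}\mathbf z$ is not torsion. If $\varepsilon(\chi)=-1$, it is torsion. In that case $\mathbf z$ itself is not torsion, by the same two statements for a twist of $\chi$ with exponent of the opposite sign. Thus $H^1(\mathcal C)$ has rank $(1-\varepsilon(\chi))/2$, which proves (2).

In (3), $\mathcal C_R$ is represented by $R^a\to R^a$ in degrees one and two, with $a=\dim H^1_f(K,V_\chi)\le1$. The kernel has rank one, so $a=1$ and the differential is zero. We obtain an exact sequence
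$$0\to H^1(K_{\mathfrak p},\mathbf M)_R\to H^2(\mathcal C)_R\to H^2(\mathbf M)_R\to0.$$
Duality for Selmer complexes [Ne, §6.3] identifies the middle term with the dual of the module $R\mathbf y$ of classes in $H^1(\mathbf M^*)_R$ that vanish at $\overline{\mathfrak p}$. The first map is the local pairing with $\operatorname{loc}_{\mathfrak p}\mathbf y$. The exact power of $t$ dividing $\operatorname{loc}_{\mathfrak p}\mathbf y$ is therefore the length of $H^2(\mathbf M)_R$. By Theorem 2.2(2), the same power exactly divides $\mathbf z$. Multiplying by elements of $\Lambda$ prime to $t$ clears denominators and kills the remaining localizations. ∎

### 2.3. Special cycles and their intersections

Let $F$ be a real quadratic field and $E=KF$. Let $\mathsf V$ be a hermitian space over $E$ of dimension $n$, with signature $(d,1)$ at one real place $v_0$ and positive definite at the other. For a neat level $L=\prod L_v$, the Shimura variety $X$ of $U(\mathsf V)$ is smooth and projective over $E$, of dimension $d$.

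For a totally positive $T\in\operatorname{Herm}_r(F)$ and $\phi\in\mathcal S(\mathsf V_f^r)^L$, Kudla's cycle of codimension $r$ is
$$Z(T,\phi)=\sum_x\phi(x)Z(x),$$
summed over the $L$-orbits of $x$ with moment matrix $T$. Here $Z(x)$ is the pushforward of the Shimura variety of $U(x^\perp)$ at level $\operatorname{Stab}_L(x)$. By the reciprocity law, an idele $a$ of $E$ permutes the geometric components of that variety through
$$(a/\bar a)^{\pm1}\in E^1\backslash\mathbb A^1_{E,f}/\det\operatorname{Stab}_L(x).\tag{2.1}$$

For nonsingular $T\in\operatorname{Herm}_n(F)$, put $\operatorname{Orb}_v(T,\phi)=\int_{U(\mathsf V_v)}\phi(h^{-1}x)\,dh$, where $x$ has moment matrix $T$ and $L_v$ has volume one. Let $\operatorname{Diff}(T)$ be the set of finite places at which there is no such $x$, and set the integral equal to zero there. If $T$ is totally positive, $\operatorname{Diff}(T)$ has odd cardinality and contains no split place.

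At an unramified place, let $\phi^0$ denote the characteristic function of tuples in a self-dual lattice. The normalized Siegel series is an integer polynomial $P_{T,v}$ with $P_{T,v}(1)=\operatorname{Orb}_v(T,\phi^0)$. A function on $\mathsf V_v^n$ is *regular* if it is supported on nonsingular moment matrices.

**Theorem 2.4** (Kudla–Rapoport, Li–Zhang). There are a finite set $S_1$ of primes, a smooth projective model $\mathcal X$ over $\mathcal O_E[1/S_1]$, and a constant $c_0\ne0$, depending only on $\mathsf V$ and $L$, with the following properties. Suppose $\phi=\phi_1\otimes\phi_2$ is regular at a place above $S_1$. Then the cycles $Z_i=Z(T_i,\phi_i)$ have disjoint supports. Let $v$ be a place of $E$ outside $S_1$.

1. If $v$ is split over $F$, the closures of the supports are disjoint above $v$.
2. Suppose $v$ is inert over $F$, the $T_i$ are unimodular at $v$, and $\phi_i=\phi^0$ at all places with the residue characteristic of $v$. Then the intersection number of the closures is
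$$(Z_1\cdot Z_2)_v=c_0\sum_TP'_{T,v}(1)\prod_{v'\ne v}\operatorname{Orb}_{v'}(T,\phi).$$
The sum is over totally positive $T$ with diagonal blocks $T_1,T_2$ and $\operatorname{Diff}(T)=\{v\}$.

This is [KR, Lemma 2.21] and [LZ, Theorem 1.2.1], in the semi-global form of [LZ, §13]. It is stated there on a finite étale cover of $\mathcal X$, which affects only $c_0$. Unimodularity makes the two Kudla–Rapoport cycles smooth at $v$, so they are the closures of their generic fibres.

**Lemma 2.5.** Let $S\supset S_1\cup\{p\}$, and let $\mathcal X_S$ be the model over $\mathcal O_E[1/S]$. Let $Z_1$ be a cycle of codimension $r$ with coefficients in $\mathcal O$, whose closure has trivial class in $H^{2r}(\mathcal X_S,\mathcal O(r))$. Let $Y\to X\setminus|Z_1|$ be a morphism from a smooth connected projective $E$-scheme of dimension $r-1$. There is $u(Y)\in E^\times\widehat\otimes\,\mathcal O$ that is a norm from the field of constants of $Y$ and satisfies $\operatorname{ord}_vu(Y)=(Z_1\cdot Y)_v$ for $v\notin S$.

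*Proof.* Let $\mathcal U$ be the complement of the closure of $|Z_1|$. Choose $\widetilde Z\in H^{2r-1}(\mathcal U,\mathcal O(r))$ whose boundary is the class of $Z_1$ with supports. Define $u(Y)$ as the image of $\widetilde Z|_Y$ under the trace
$$H^{2r-1}(Y,\mathcal O(r))\to H^1(E,\mathcal O(1)).$$
This trace factors through corestriction from the field of constants.

The valuation at $v$ is the boundary map on $H^1(E_v,\mathcal O(1))$, and trace commutes with boundary maps. Up to a universal sign, the valuation is thus the trace of the cup product of the classes of the two closures, with supports in their intersection above $v$. This is their intersection number; see also [LL, Appendix B]. ∎

### 2.4. Eisenstein series and doubling

Let $G=U(r,r)$ and $\mathbf G=U(n,n)$ be the quasi-split groups for $E/F$, with block embedding $\iota\colon G\times G\to\mathbf G$. Write $\dagger$ for conjugation by $\operatorname{diag}(1_r,-1_r)$. For a Hecke character $\xi$ of $E$ of odd order, let $I(s,\xi)$ be the Siegel degenerate principal series of $\mathbf G$. We use the following standard facts [KS], [Li1, §2 and Appendix A], [LL, §3].

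**(D1)** At a finite place, $I_v(0,1)$ is the direct sum of the irreducible spaces of Siegel–Weil sections $\mathbf f_\phi(g)=\omega(g)\phi(0)$, one for each hermitian space of dimension $n$. For nonsingular $T$, the Whittaker integral $W_T(\mathbf f_\phi)$ is a fixed nonzero multiple of $\operatorname{Orb}_v(T,\phi)$. For the positive definite Gaussian at a real place, $W_T$ vanishes unless $T>0$, and is then a fixed multiple of the holomorphic exponential.

At an unramified place, we normalize the spherical section by the factor $\prod_{i=1}^nL_v(2s+i,\xi|_F\,\eta_{E/F}^{n-i})$. Its Whittaker integral at $s=0$ is then $P_{T,v}(\xi(\varpi_v))$, where $\varpi_v$ is a uniformizer of $F_v$.

**(D2)** If $\mathcal E$ is the Eisenstein series of $\otimes\mathbf f_v$ and $f$ lies in a cuspidal representation $\pi$, then
$$\int_{[G]}\mathcal E(\iota(g,g'),s)\,\overline f(g)\,dg=\xi(\det g')\,\bigl(\otimes_v\mathcal Z_v(s)\overline f\bigr)(g'^\dagger),$$
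where
$$\mathcal Z_v(s)=\int_{G(F_v)}\mathbf f_v(\delta\iota(g,1))\,\overline\pi_v(g)\,dg.$$
Here $\delta$ is a fixed integral representative of the open orbit. The normalized spherical section gives the factor $L(s+\frac12,\overline\pi_v\times\xi_v)$. For tempered $\pi_v$, the integral converges at $s=0$. For the Gaussian, it is nonzero on the holomorphic vector of weight $n$.

**(D3)** At an unramified place, a spherical Hecke operator $\mathsf h$ of $U(\mathsf V_v)$ acts on $\phi^0\in\mathcal S(\mathsf V_v^r)$ as a spherical Hecke operator $\widehat{\mathsf h}$ of $G(F_v)$ does. The map $\mathsf h\mapsto\widehat{\mathsf h}$ identifies Satake parameters, up to passing to the contragredient.

## 3. Construction of the cycles

Throughout this section $\chi$ has exponent $d$ and root number $-1$, and $\dim H^1_f(K,V_\chi)\le1$. The case of exponent $-d$ follows by conjugation. A subscript $E$ on a character of $K$ denotes composition with the norm.

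### 3.1. Auxiliary characters and a cusp form

Fix an odd inert prime $\ell\notin\Sigma$.

**Lemma 3.1.** There are a real quadratic field $F$ ramified at $\ell$ and self-dual characters $\chi_1=\chi,\chi_2,\dots,\chi_n$ of exponents $d,d-2,\dots,-d$ with the following properties. Let $\eta$ be the quadratic character of $E/K$, and put $\mathcal A=\{\chi_i,\chi_i\eta:1\le i\le n\}$.

1. $L(\frac12,\chi')\ne0$ for every $\chi'\in\mathcal A\setminus\{\chi\}$.
2. The $\chi_{i,E}$ are pairwise distinct at the place $v_\ell$ above $\ell$, which is inert in $E/F$.
3. Some element $g_\ell$ of inertia at $\ell$, trivial in the tame pro-$p$ quotient, satisfies $\eta(g_\ell)=-1$ and acts nontrivially on $V_{\chi'}$ for every $\chi'\in\mathcal A\setminus\{\chi\}$.

*Proof.* The newform attached to $\chi$ has trivial central character and sign $-1$. Its twist by an imaginary quadratic field in which every prime of the level splits has sign $+1$. By [FH, Theorem B], there is such a field $K'$, ramified at $\ell$, for which the twist has nonzero central value. Let $F$ be the real subfield of $KK'$. Then $L(\frac12,\chi\eta)\ne0$.

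The product of the local norm-one groups at the nonsplit places embeds as a closed subgroup of the compact group $\mathbb A_K^\times/K^\times\mathbb A_{\mathbb Q}^\times$. We may therefore prescribe a character $\nu_i$ of the latter group at all nonsplit places. For $i\ge2$, let $k_i$ be the required exponent and make these choices:

- at infinity, $\nu_i$ has exponent $k_i-d$;
- at $\ell$, it has $\ell$-power order and conductor exponent $a_i\ge2$, where the $a_i$ are distinct and $(-1)^{a_i}=-\operatorname{sgn}k_i$;
- at the other nonsplit places, it is trivial.

Put $\chi_i=\chi\nu_i$. The conductor exponents of $\chi$ and $\chi\eta$ at $\ell$ are $0$ and $1$, while those of $\chi_i$ and $\chi_i\eta$ are both $a_i$. The local formulas of §2.1 give
$$\varepsilon(\chi_i)=\varepsilon(\chi_i\eta)=-(-1)^{a_i}\operatorname{sgn}k_i=1.$$
By Theorem 2.2(3), a further twist by a $\Gamma$-character of finite order achieves (1). It does not change the components at $\ell$. Those of the $\nu_i$ are distinct, nontrivial and of odd order, which gives (2).

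For (3), choose $g_\ell$ in a pro-$\{2,\ell\}$ subgroup of inertia. Require that it map to a generator of the $2$-part of $\mathbb F_{\ell^2}^\times$, and to a generator of the pro-$\ell$ part $\mathbb Z_\ell$ of $K_\ell^\times/\mathbb Q_\ell^\times$. Then $\eta(g_\ell)=-1$, and each $\nu_i(g_\ell)$ is a nontrivial root of unity of odd order. ∎

**Proposition 3.2.** There are a tempered cuspidal representation $\pi$ of $G$, a factorizable holomorphic vector $f\in\pi$ of weight $n$, a space $\mathsf V$ as in §2.3, and factorizable functions $\phi_1,\phi_2\in\mathcal S(\mathsf V_f^r)$ such that:

1. the standard $L$-function of $\overline\pi$ is $\prod_iL(s,\chi_{i,E})$;
2. $\phi_1\otimes\phi_2$ is regular at $v_\ell$;
3. its Siegel–Weil section satisfies $\mathcal Z_v(0)\overline f_v\ne0$ at every finite place.

*Proof.* We apply Mok's classification [Mo, Theorems 2.5.1 and 2.5.2] to the generic parameter $\boxplus_i\chi_{i,E}$. Its archimedean packets contain the holomorphic discrete series of weight $n$, and all its local packets are tempered.

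By Lemma 3.1(2), the parameter is discrete at $v_\ell$, and the global component group maps isomorphically onto the local one. Every character of this group occurs in the local packet. We can thus choose the other local components freely and satisfy the multiplicity formula at $v_\ell$. The resulting representation is discrete and tempered at infinity, hence cuspidal. It is square-integrable at $v_\ell$.

At a finite place, sections supported in the open orbit show that $\mathcal Z_v(0)\overline f_v$ is not identically zero. By (D1), we may choose $\mathsf V_v$ and $\phi_{1,v},\phi_{2,v}$ satisfying (3), with unramified data almost everywhere. Lemma A.1 gives (2).

The collection $(\mathsf V_v)$, taken positive definite at infinity, is incoherent. This is the root number dichotomy of [Li1, §2]. Indeed, for a coherent collection the Siegel–Weil formula shows that the Eisenstein series is not identically zero at $s=0$. The intertwining operator then acts by $+1$ on the corresponding irreducible space of sections. The functional equation and (D2) would make $\prod_iL(s,\chi_{i,E})$ vanish to even order at $\frac12$, whereas its order is odd. Changing the signature at $v_0$ gives $\mathsf V$. ∎

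Fix a neat level $L$ that fixes $\phi_1$ and $\phi_2$. Let $S_0$ be a finite set of primes containing $2$, $p$, $\ell$ and $S_1$, outside which all these data are unramified. Let $\mathfrak m$ be the system of Hecke eigenvalues outside $S_0$ that sends $\mathsf h$ to the eigenvalue of $\widehat{\mathsf h}$ on $\pi$. Put
$$H=H^d(X_{\overline E},\overline{\mathbb Q}_p(r))_{\mathfrak m}.$$

### 3.2. The extreme Hodge summand

**Lemma 3.3.** The system $\mathfrak m$ occurs only in degree $d$. The irreducible constituents of $H$ all lie among the $V_{\chi_i}|_{G_E}$, or all lie among the $V_{\chi_i^c}|_{G_E}$.

*Proof.* At almost all primes of degree one, Frobenius is annihilated by the Hecke polynomial [We], [DHKZ]. On the $\mathfrak m$-part its roots have weight $d$, so purity gives the first assertion. By (D3) and Chebotarev, $\prod_i(\sigma-\rho_i(\sigma))$ annihilates $H$ for every $\sigma\in G_E$, where $(\rho_i)$ is one of the two displayed families.

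Let $U$ be a constituent, and let $\mathcal G$ be the Zariski closure of the image of $G_E$ in $GL(U)\times\mathbb G_m^n$. It is reductive, and the derived group of $\mathcal G^0$ acts unipotently. Hence $\mathcal G^0$ is a torus. The $\rho_i$ are distinct on $\mathcal G^0$ and extend to $\mathcal G$, so $\mathcal G^0$ acts on $U$ through a single $\rho_i$.

An eigenvalue of $\sigma$ on $U\otimes\rho_i^{-1}$ is constant on $\sigma\mathcal G^0$ and equals some $\rho_{i'}/\rho_i$ there. This forces $i'=i$. The finite group $\mathcal G/\mathcal G^0$ thus acts trivially on $U\otimes\rho_i^{-1}$, and $U=\rho_i$. ∎

**Proposition 3.4.** Every holomorphic $d$-form on $X$ with eigensystem $\mathfrak m$ or $\overline{\mathfrak m}$ is a linear combination of traces of forms $a^*(dz_1\wedge\dots\wedge dz_d)$. Here $a\colon X'\to A^d$ is a morphism from a component of a finite cover of $X_{\overline{\mathbb Q}}$.

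*Proof.* At infinite level, the forms $a^*(dz_1\wedge\dots\wedge dz_d)$ span a $U(\mathsf V_f)$-stable subspace $\mathcal W$ of the holomorphic $d$-forms. It suffices to show that no irreducible automorphic representation $\sigma$ generated by a form with the given eigensystem is orthogonal to $\mathcal W$.

Choose coordinates on the maximal compact subgroup $U(d)\times U(1)$ at $v_0$ so that the holomorphic tangent space has highest weight $(1,0,\dots,0;-1)$. The holomorphic forms in $\sigma$ have the type $\tau=(1,\dots,1;-d)$, which occurs once in $\sigma_{v_0}$. At the other real place $\sigma$ is trivial.

The partial standard $L$-function of $\sigma$ is a product of $n$ Hecke $L$-functions. Let $\mu$ be the character among them with exponent $-d$ at $v_0$. Then $L^{S_0}(s,\sigma\times\mu^{-1})$ has a pole at $s=1$. By [Li2, Theorem B.4] (see also [Wu]), $\sigma$ pairs nontrivially with the theta kernel, with splitting character $\mu$, of some skew-hermitian space $\mathsf W$ of dimension $d$.

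If $\mathsf W$ has signature $(a,b)$ at $v_0$, its Fock space is the polynomial algebra
$$\operatorname{Sym}\bigl((\mathbb C^d\otimes\mathbb C^a)\oplus(\overline{\mathbb C}{}^d\otimes\mathbb C^b)\oplus\overline{\mathbb C}{}^a\oplus\mathbb C^b\bigr),$$
twisted by the vacuum weight $(-b,\dots,-b;-a)$. A highest weight of $U(d)$ in this polynomial algebra has at most $a$ positive entries. Hence $\tau$ can occur only if $a=d$. It then occurs once, as the determinant on $\mathbb C^d\otimes\mathbb C^d$.

At the other real place, the polynomial algebra contains no nontrivial character of $U(n)$, because $d<n$. The vacuum must therefore be invariant. This forces $\mathsf W$ to be definite there, and the invariants are then the constants.

Diagonalize $\mathsf W=\bigoplus_i\mathsf W_i$. Write $\mu=\mu_1\cdots\mu_d$ with self-dual characters $\mu_i$ of weight one, whose infinity type has the signs of that of $\mu$ and is thus induced from $K$. On $U(\mathsf V)$, the theta kernel of $\mathsf W$ is the product of the kernels of the lines $\mathsf W_i$.

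In each factor the linear polynomials on $\mathbb C^d$ have type $(1,0,\dots,0;-1)$ and are killed by the lowering operators. They define holomorphic one-forms. The determinant defines the wedge product of these one-forms. Since a finite Schwartz function is a sum of pure tensors, $\sigma$ pairs nontrivially with such a wedge product.

By [Li2, Theorem 1.1 and Proposition 4.13], each one-form is a combination of pullbacks from the CM abelian variety attached to $\mu_i$ or $\mu_i^c$. Since the infinity type is induced from $K$, that variety is geometrically isogenous to a power of $A$. The wedge product therefore lies in $\mathcal W$. ∎

**Corollary 3.5.** Suppose that a homologically trivial cycle of codimension $r$ on $X$ has nonzero Abel–Jacobi component in $H^1(E,H)$. Then $H^1_f(K,V_\chi)$ contains a nonzero elliptic class.

*Proof.* Let $I\subset H^d(X_{\overline E},\overline{\mathbb Q}_p(r))$ be spanned by the images of $N_j$ under all algebraic correspondences from $A^d$ to $X$ over $\overline{\mathbb Q}$. It is stable under $G_E$ and the Hecke algebra. It comes from a rational Hodge substructure of types $(d,0)+(0,d)$, on which the cup product is nondegenerate by Hodge–Riemann. Hence $H=I_{\mathfrak m}\oplus I^\perp_{\mathfrak m}$.

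Proposition 3.4 shows that $I_{\mathfrak m}$ accounts for all classes of these two Hodge types in the $\mathfrak m$-part. Thus $I^\perp_{\mathfrak m}$ has neither extreme Hodge–Tate weight at the fixed embedding of $E$. By Lemma 3.3, its constituents come from $\chi_2,\dots,\chi_{n-1}$ or their conjugates.

We have
$$H^1_f(E,V_{\chi_i})=H^1_f(K,V_{\chi_i})\oplus H^1_f(K,V_{\chi_i\eta}).$$
By Lemma 3.1(1) and Proposition 2.3(1), this group vanishes for $i\ge2$ and equals $H^1_f(K,V_\chi)$ for $i=1$. Induction on the length shows that $H^1(E,I^\perp_{\mathfrak m})$ has no nonzero class that is de Rham at $p$. The given class therefore lies in $H^1(E,I_{\mathfrak m})$.

By nondegeneracy, finitely many transposed correspondences define a map to a direct sum of copies of $N_j$ that is injective on $I$ and zero on $I^\perp$. This sum is semisimple over a finite extension, so the injection has an equivariant retraction. Hence the given class is elliptic, and $I_{\mathfrak m}$ is a direct sum of characters. A nonzero component of the class must belong to $\chi$ or $\chi^c$. Conjugating if necessary finishes the proof. ∎

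### 3.3. Tame derivatives of central values

Put $\Delta_m=\mathbb Z/p^m$. For $a=\sum_{i=0}^{p^m-1}a_i[i]\in\overline{\mathbb Q}_p[\Delta_m]$, define
$$\operatorname{aug}a=\sum a_i,\qquad Da=\sum ia_i.$$
A sequence of such elements is *bounded* if all their coefficients are $p$-adically bounded. Writing $o(1)$ for a sequence that tends to zero $p$-adically, bounded sequences satisfy
$$D(a_mb_m)=Da_m\operatorname{aug}b_m+\operatorname{aug}a_m\,Db_m+o(1).\tag{3.1}$$

**Proposition 3.6.** Let $S$ be a finite set of primes. There are primes $\mathfrak q_m$ of $K$ outside $S$ and surjections $\lambda_m\colon\mathbb A_K^\times/K^\times\to\Delta_m$ with the following properties.

1. $\mathfrak q_m$ has degree one. Its residue characteristic $q_m$ is inert in $F$ and congruent to $1$ modulo $p^m$.
2. $\lambda_m$ has conductor $\mathfrak q_m$ and is trivial at every place above $S$.
3. Define $\Theta_m\in\mathbb C[\Delta_m]$ by
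$$\xi(\Theta_m)=\prod_{\chi'\in\mathcal A}L^{\mathfrak q_m}(\tfrac12,\chi'\cdot\xi\circ\lambda_m)$$
for all characters $\xi$ of $\Delta_m$. Then $D\Theta_m$ does not tend to zero.

*Proof.* Enlarge $S$ to contain $S_0$ and the primes below the sets $\Sigma$ for all $\chi'\in\mathcal A$. Take the classes of Proposition 2.3(3).

Let $\Omega$ be generated over $K^{\mathrm{ab}}$ by all $p$-power roots of $S$-units. The characters $V_\chi$ and $V_{\chi^c}$ are neither trivial nor cyclotomic. By inflation–restriction, $x$ and $y$ therefore restrict to nonzero homomorphisms on $G_\Omega$. Choose $h\in G_\Omega$ on which both are nonzero, and put $\gamma=g_\ell h$.

This element acts trivially on $\mathbf M$, on $\mu_{p^\infty}$, and on all $p$-power roots of $S$-units. Since $x$ and $y$ are unramified at $\ell$, we have $x(\gamma)y(\gamma)\ne0$.

Put $\Lambda_m=\Lambda/(p^m,t^{e+1})$. By Chebotarev, choose primes $\mathfrak q_m$ of degree one whose Frobenius elements $\mathrm{Fr}_m$ converge to $\gamma$ in the Galois group of the maximal extension unramified outside $S$. We may require that $\eta(\mathrm{Fr}_m)=-1$ and that $\mathrm{Fr}_m$ act trivially on:

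- $\mu_{p^m}$ and $M/p^m$;
- the $p^m$-th roots of the $S$-units;
- an anticyclotomic layer whose group ring surjects onto $\Lambda_m$.

This gives (1). Since $p\nmid6h_K$, the $p$-part of the ray class group modulo $\mathfrak q_m$ is that of $(\mathcal O_K/\mathfrak q_m)^\times$. Its quotient of order $p^m$ defines $\lambda_m$. The $S$-units are $p^m$-th powers modulo $\mathfrak q_m$, which gives (2).

Let $K_m$ be the field cut out by $\lambda_m$. By Theorem 2.2(1), $\Theta_m$ is the product over $\chi'\in\mathcal A$ of the bounded elements
$$\theta_m(\chi')=\sum_\sigma\beta(\operatorname{loc}_{\mathfrak p}\sigma z_{K_m})[\lambda_m(\sigma)],$$
each formed with the Euler system of $\chi'$. Their augmentations are $(1-\chi'(\mathfrak q_m)q_m^{-1/2})L(\frac12,\chi')$. These vanish for $\chi'=\chi$. They have nonzero limits for $\chi'\ne\chi$, by Lemma 3.1(1) and (3). By (3.1), it remains to prove that $D\theta_m(\chi)$ does not tend to zero.

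Let $\kappa\in H^1(K,\mathbf M\otimes\Lambda_m)$ be the Kolyvagin derivative class at $\mathfrak q_m$. It is unramified outside $\Sigma\cup\{\mathfrak q_m\}$, and its singular part at $\mathfrak q_m$ is a unit multiple of $\mathbf z(\mathrm{Fr}_m)$ [Ru2, Theorems 4.5.1 and 4.5.4].

Pair $\kappa$ with $\mathbf y$. Only $\mathfrak p$ and $\mathfrak q_m$ contribute to the sum of local invariants. After multiplication by $b$, global duality gives
$$t^eb\,\langle\kappa,\mathbf u\rangle_{\mathfrak p}=(\text{unit})\cdot t^e\,\mathbf x(\mathrm{Fr}_m)\,\mathbf y(\mathrm{Fr}_m)\quad\text{in }\Lambda_m.$$
Let $\kappa_0$ be the reduction of $\kappa$ modulo $t$. Since $t^e\Lambda_m\simeq\mathcal O/p^m$, we obtain
$$b(0)\langle\kappa_0,u\rangle_{\mathfrak p}\equiv(\text{unit})\cdot x(\mathrm{Fr}_m)y(\mathrm{Fr}_m)\pmod{p^m}.$$
The right side is bounded away from zero for large $m$.

By construction of the derivative class, the restriction of $\kappa_0$ to $K_m$ is $\sum_\sigma\lambda_m(\sigma)\sigma z_{K_m}$, up to a class killed by the order of the finite group $(V_\chi/M)^{G_K}$. The prime $\mathfrak p$ splits completely in $K_m$, and $\langle\,\cdot\,,u\rangle_{\mathfrak p}$ is a constant multiple of $\beta$. Hence $\langle\kappa_0,u\rangle_{\mathfrak p}$ is a constant multiple of $D\theta_m(\chi)$, up to $o(1)$. This proves (3). ∎

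### 3.4. Reciprocity and the main theorem

**Proposition 3.7.** Some homologically trivial cycle of codimension $r$ on $X$ has nonzero Abel–Jacobi component in $H^1(E,H)$.

*Proof.* Suppose that all these components vanish. We first fix data independent of $m$, and then show that $D\Theta_m\to0$.

*The fixed data.* Apply to $\overline f$ the operators $\mathcal Z_v(0)$ at infinity and above $S_0$, and compose with $\dagger$. By Proposition 3.2, the result is a nonzero holomorphic cusp form. It has a nonzero $T_2$-th Fourier coefficient at some $g_2\in G(\mathbb A_{F,f})$, with $T_2$ totally positive. By weak approximation, we may take $g_2$ trivial at $v_\ell$.

Let $\mathcal M$ be the space of holomorphic forms on $G$ of weight $n$ and of a level, hyperspecial outside $S_0$, that fixes $f$ and $\phi_1$. It is finite-dimensional. The Petersson product with $f$ on $\mathcal M$ is therefore a finite linear combination of Fourier coefficients. These are indexed by pairs $(T_1,g_1)$, with $g_1$ trivial at $v_\ell$.

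Choose a spherical Hecke operator $\mathsf h_0$ with $\mathfrak m(\mathsf h_0)=1$ that projects the geometric cohomology of $X$ onto its $\mathfrak m$-part. Put $\mathsf h=\mathsf h_0^3$. For each pair with $T_1$ totally positive, put
$$\phi_1'=\mathsf h\,\omega(g_1)\phi_1,\qquad\phi_2'=\omega(g_2)\phi_2,\qquad Z_1=Z(T_1,\phi_1').$$
The function $\phi_1'\otimes\phi_2'$ is still regular at $v_\ell$. Choose $S\supset S_0$ so that, outside $S$, the operator $\mathsf h_0$ and the $g_i$ are trivial, the $T_i$ are unimodular, and the correspondences defining $\mathsf h_0$ extend to finite étale correspondences.

The Hochschild–Serre filtration on $H^{2r}(\mathcal X_S,\overline{\mathbb Q}_p(r))$ has three graded pieces. By Lemma 3.3, $\mathsf h_0$ kills the outer two. For any cycle $Z$, our assumption says that $\mathsf h_0^2Z$ is zero in the middle one. Thus $Z_1=\mathsf h_0^3Z(T_1,\omega(g_1)\phi_1)$ has trivial class. Lemma 2.5 applies to a fixed nonzero multiple of $Z_1$.

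*The Eisenstein series.* Apply Proposition 3.6 to $S$, and write $q=q_m$ and $\lambda=\lambda_m\circ N_{E/K}$. The prime $q$ is a place of $F$. It splits in $E$ as $w\overline w$, with $w=\mathfrak q_m\mathcal O_E$. The character $\lambda$ is ramified only at $w$ and is trivial above $S$.

Regard a character $\xi$ of $\Delta_m$ as a Hecke character of $E$ through $\lambda$. Form the Eisenstein series from the following sections:

- the Gaussian sections at infinity;
- the Siegel–Weil sections of $\phi_1\otimes\phi_2$ above $S_0$;
- the section of Lemma A.2 at $q$;
- the normalized spherical sections elsewhere.

It is holomorphic at $s=0$, because $\xi|_F\,\eta_{E/F}\ne1$. Let $\mathcal E_\xi$ be its value there.

By Lemma A.1, the section at $v_\ell$ is supported in the big cell, and we may extend it in $s$ with fixed restriction to that cell. At points trivial at $v_\ell$, every Fourier coefficient is therefore a product of local Whittaker integrals. The singular coefficients vanish. By (D1), only totally positive indices occur, and $\mathcal E_\xi$ is holomorphic of weight $n$.

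Let $\mathcal F_\xi$ be the $T_2$-th Fourier coefficient of $\mathcal E_\xi\circ\iota$ in the second variable, taken at $g_2$. It belongs to $\mathcal M$, since the section at $q$ is spherical in the first variable. By (D2) and Lemma A.2(1),
$$\langle\widehat{\mathsf h}\mathcal F_\xi,f\rangle=\langle\mathcal F_\xi,f\rangle=c\,\xi(\Theta_m),$$
where $c\ne0$ is independent of $m$ and $\xi$. Here we use that $\xi$ is trivial above $S$.

By (D1), (D3) and Lemma A.2(2), the coefficient of $\widehat{\mathsf h}\mathcal F_\xi$ indexed by $(T_1,g_1)$ is a constant multiple of $\xi(a_m)$, where
$$a_m=\sum_T\operatorname{Orb}_S(T,\phi_1'\otimes\phi_2')\;W_{T,q}\prod_{v\notin S,\ v\ne q}P_{T,v}([\lambda(\varpi_v)]).\tag{3.2}$$
This finite sum runs over totally positive $T$ with diagonal blocks $T_1,T_2$. Hence $\Theta_m$ is a linear combination, with coefficients independent of $m$, of finitely many elements (3.2). It suffices to show $Da_m\to0$ for each of them.

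*The derivative.* The terms of (3.2) are uniformly bounded. Indeed, the orbital integral is an integer combination of values of a fixed Schwartz function, and the other factors are integral.

A term vanishes if $\operatorname{Diff}(T)$ meets $S$. Otherwise, each $v\in\operatorname{Diff}(T)$ contributes a factor of augmentation $P_{T,v}(1)=0$. By (3.1), only terms with $\operatorname{Diff}(T)$ a single place contribute to the derivative, up to $o(1)$.

Let $Z_2$ be the special cycle for $T_2$ and for $\phi_2'$ with its $q$-component replaced by the function $\phi^\sharp$ of Lemma A.2. Theorem 2.4(2) gives
$$c_0\,Da_m=\sum_{v\notin S\text{ inert}}\lambda(\varpi_v)\,(Z_1\cdot Z_2)_v+o(1).\tag{3.3}$$

*The reciprocity law.* Write $Z_2$ as a combination of connected components $Y$ of the Shimura varieties defining the cycles $Z(x)$. The coefficients are bounded. Those with $\phi^\sharp(x_q)$ divisible by $q^2-1$ contribute $o(1)$ to (3.3).

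For each remaining component, Lemma A.2(3) shows that $\lambda$ vanishes on $\det\operatorname{Stab}_L(x)$. By (2.1), the character $\lambda-\lambda^c$ is trivial on the Galois group of the field of constants of $Y$. The class $u=u(Y)$ is a norm from that field, so
$$\lambda_w(u)=(\lambda^c)_w(u).$$
The character $\lambda^c$ is unramified at $w$. By Theorem 2.4(1), $u$ has valuation zero at every split place outside $S$, including $w$. Thus $\lambda_w(u)=0$. The local symbols also vanish at the other split places and above $S$. Global reciprocity now reads
$$\sum_{v\notin S\text{ inert}}\lambda(\varpi_v)\operatorname{ord}_vu\equiv0\pmod{p^m}.$$
By Lemma 2.5, the right side of (3.3) is $o(1)$. Hence $D\Theta_m\to0$, contradicting Proposition 3.6. ∎

**Theorem 3.8.** Let $K$ be an imaginary quadratic field, let $p\nmid6h_K$ split in $K$, and let $A/\overline{\mathbb Q}$ have complex multiplication by $K$. Let $\chi$ be a self-dual Hecke character of $K$ of weight $2j+1\ge3$ and root number $-1$. If $\dim H^1_f(K,V_\chi)\le1$, then $H^1_f(K,V_\chi)$ is one-dimensional and is spanned by an elliptic class. Thus, over a finite extension, it comes from homologically trivial cycles of codimension $j+1$ on $A^{2j+1}$.

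*Proof.* The dimension is one by Proposition 2.3(3). Proposition 3.7 and Corollary 3.5 give a nonzero elliptic class. ∎

## 4. Powers of a CM elliptic curve

Let $A/\mathbb Q$ have complex multiplication by $K$, with unitary Hecke character $\psi$. Then $h_K=1$, the plane $N_j$ is defined over $\mathbb Q$, and $N_j\otimes\overline{\mathbb Q}_p=\operatorname{Ind}_K^{\mathbb Q}V_{\psi^{2j+1}}$. Put $\varepsilon_j=\varepsilon(\psi^{2j+1})$. Write $\operatorname{Griff}^r$ for the group of homologically trivial cycles of codimension $r$ over the indicated field, modulo algebraic equivalence.

**Theorem 4.1.** Let $p\ge5$ split in $K$. For all but finitely many $j$, the group $H^1_f(\mathbb Q,N_j)$ has dimension $(1-\varepsilon_j)/2$, and the Abel–Jacobi map
$$\operatorname{Griff}^{j+1}(A^{2j+1}/\mathbb Q)\otimes\mathbb Q_p\longrightarrow H^1_f(\mathbb Q,N_j)$$
is surjective.

*Proof.* The avatar of $\psi^2$ takes values in $\mathbb Z_p^\times$, so $\psi^{2(p-1)}$ is a $\Gamma$-character. Apply Proposition 2.3(2) to one representative of each class of $j$ modulo $p-1$. Shapiro's lemma then gives the dimension formula.

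If the dimension is one, Theorem 3.8 gives a nonzero elliptic class for $\psi^{2j+1}$. Over any number field containing $K$, an equivariant map $N_j\to V_{\psi^{2j+1}}$ is a multiple of the projection, since the two lines of $N_j$ have different Hodge–Tate weights. Corestriction therefore gives a cycle over $K$ with nonzero class in $H^1_f(K,N_j)$.

The span of such classes is stable under complex multiplication and under conjugation, and conjugation is semilinear for the action of $K$. The span therefore contains a nonzero invariant class. Taking traces gives a cycle over $\mathbb Q$ with nonzero class. ∎

**Corollary 4.2.** For $A$ and $p$ as in Theorem 4.1, the cokernel of
$$\operatorname{CH}^{m+1}(A^{2m+1})_{\mathrm{hom}}\otimes\mathbb Q_p\longrightarrow H^1_f\bigl(\mathbb Q,\operatorname{Sym}^{2m+1}H^1(A)(m+1)\bigr)$$
has dimension bounded independently of $m$. The rank of $\operatorname{Griff}^{m+1}(A^{2m+1}/\mathbb Q)$ is at least $m/2-O(1)$.

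*Proof.* Correspondences built from endomorphisms of $A$ identify the symmetric power with $\bigoplus_{j=0}^mN_j$, where $N_0=H^1(A)(1)$. Theorem 4.1 gives the bound on the cokernel.

The finite part of the root number of $\psi^k$ is periodic in odd $k$, because the nonsplit local components of $\psi$ have finite order. It changes sign with $k$, because $\psi^k$ and $\psi^{-k}$ have the same root number. Hence $\varepsilon_j=-1$ for $m/2+O(1)$ values of $j\le m$, and the rank estimate follows. ∎

**Corollary 4.3.** Let $A/\overline{\mathbb Q}$ be any CM elliptic curve, let $j\ge1$, and let $p\nmid6h_K$ split in its CM field $K$. The image of $\operatorname{Griff}^{j+1}(A^{2j+1}/\overline{\mathbb Q})$ spans an infinite-dimensional subspace of $\varinjlim_kH^1(k,N_j)$.

*Proof.* Changing the parity of a conductor exponent at an inert prime, as in Lemma 3.1, gives a self-dual $\chi$ of exponent $2j+1$ and root number $-1$. By Proposition 2.3(2), Theorem 3.8 applies to $\chi\nu$ for infinitely many $\Gamma$-characters $\nu$ of finite order.

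Over finite extensions, all the $V_{\chi\nu}$ become isomorphic to one line $V_0\subset N_j\otimes\overline{\mathbb Q}_p$. Their elliptic classes give nonzero elements of $\varinjlim_kH^1(k,V_0)$ in the span of the Abel–Jacobi image. The Galois group of a fixed field of definition acts on these elements through infinitely many distinct characters. They therefore span an infinite-dimensional space. ∎

## 5. Conclusion

Theta one-forms carry the relevant extreme Hodge summand of a unitary Shimura variety to a power of a CM elliptic curve. A single tame character then detects special cycles in that summand, without any intersection theory at the bad places. Together these steps realize the rank-one Selmer groups of self-dual Hecke characters of root number $-1$, at split primes $p\nmid6h_K$, on the abelian varieties where they were predicted.

Our hypothesis is on the Selmer group. We do not prove that a simple zero of the complex $L$-function implies it, and we do not treat supersingular primes or Selmer groups of larger rank. The Tate conjecture of [BDP1] also remains open: the argument produces the cycles on $A^{2j+1}$ without producing a correspondence with a Kuga–Sato variety.

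## Appendix A. Local sections

### A.1. Regular support at a square-integrable place

**Lemma A.1.** Let $v$ be a nonsplit finite place, let $\pi_v$ be square-integrable, and let $0\ne f_v\in\pi_v$. There are $\mathsf V_v$ and $\phi_1,\phi_2\in\mathcal S(\mathsf V_v^r)$ such that $\phi_1\otimes\phi_2$ is regular and $\mathcal Z_v(0)\overline f_v\ne0$.

The Siegel–Weil section of any regular function has compact support in the big cell, and its singular Whittaker integrals vanish.

*Proof.* On the big cell $\operatorname{Herm}_n(F_v)$, the section $\mathbf f_\phi$ is a multiple of the Fourier transform of $T\mapsto\operatorname{Orb}_v(T,\phi)$. If $\phi$ is regular, the latter function is smooth and compactly supported on nonsingular matrices. This proves the last assertion, by continuity outside the cell.

Every smooth compactly supported function on nonsingular matrices is a sum of two such orbital integrals, one for each hermitian space. By Plancherel's theorem, the corresponding sections span a dense subspace of the unitary completion of $I_v(0,1)$.

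Restriction to the open orbit also identifies this completion with $L^2(G(F_v))$. Integration against a nonzero matrix coefficient of $\overline f_v$ is therefore a nonzero continuous functional on it. It is nonzero on the section of some regular $\phi$. Finally, $\phi$ is a finite sum of regular pure tensors. ∎

### A.2. The section at the auxiliary prime

Keep the notation of Proposition 3.7. Let $\mathfrak o$ be the ring of integers of $F_q$, with uniformizer $\varpi$ and residue field $k$ of order $q^2$. The component $\xi_w$ is tamely ramified, and $\xi_{\overline w}$ is unramified. Identify $\mathsf V_q^r$ with the pairs $(x,y)\in M_{n\times r}\times M_{r\times n}$. The moment matrix is $yx$, and $h\in GL_n(F_q)$ acts by $(hx,yh^{-1})$.

**Lemma A.2.** There are sections $\mathbf f_\xi$ of $I_q(s,\xi)$, holomorphic at $s=0$ and invariant under $\iota(G(\mathfrak o),1)$, and a $GL_n(\mathfrak o)$-invariant Schwartz function $\phi^\sharp$ with values in $\mathbb Z[1/q]$, such that:

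1. $\mathcal Z_q(0)$ acts on the spherical vector by the Euler factor at $\overline w$ alone;
2. for nonsingular $T$, one has $W_T(\mathbf f_\xi)=\xi(W_{T,q})$ at $s=0$, where $W_{T,q}\in\overline{\mathbb Z}_p[\Delta_m]$ has augmentation $\operatorname{Orb}_q(T,\phi^0\otimes\phi^\sharp)$;
3. if $\phi^\sharp(x,y)$ is not divisible by $q^2-1$, every element of $GL_n(\mathfrak o)$ fixing $(x,y)$ has determinant congruent to $1$ modulo $\varpi$.

*Proof.* Identify $\mathbf G(F_q)$ with $GL_{2n}(F_q)$ through $\overline w$. Write an $n\times2n$ matrix as $(x_1,x_2,x_1',x_2')$, so that the $i$-th copy of $G$ acts on the square matrix $(x_i,x_i')$. Put $\Phi=\Phi_1\otimes\Phi_2$, where
$$\Phi_1=\mathbf 1_{M_n(\mathfrak o)},\qquad\Phi_2=\mathbf 1_{GL_n(\mathfrak o)}\cdot(\xi_w\circ\det)^{-1}.$$
Define the Godement section
$$\mathbf f_\xi(g)=\xi_{\overline w}(\det g)|\det g|^{s+n/2}\int_{GL_n}\Phi((0,h)g)\,\xi_w\xi_{\overline w}(\det h)\,|\det h|^{2s+n}\,dh,$$
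where $GL_n(\mathfrak o)$ has volume one. It converges at $s=0$ and has the stated invariance.

The two square blocks of $(0,h)\delta$ are $h$ and $h\operatorname{diag}(1_r,-1_r)$. Since $\xi$ has odd order,
$$\mathbf f_\xi(\delta\iota(g,1))=\xi_{\overline w}(\det g)\,|\det g|^{s+n/2}\,\mathbf 1_{M_n(\mathfrak o)}(g).$$
The unramified Godement–Jacquet integral gives (1).

Let $\widehat\Phi$ be the partial Fourier transform in $(x_1',x_2')$. In the Whittaker integral, the substitution $x'=hb$ gives, first for large $s$ and then at $s=0$,
$$W_T(\mathbf f_\xi)=\int_{GL_n}\widehat\Phi(h,Th^{-1})\,\xi_w\xi_{\overline w}(\det h)\,dh.$$
The integrand has compact support and is left invariant under $GL_n(\mathfrak o)$. The integral is thus a finite sum of its values. These are obtained by evaluating at $\xi$ fixed elements of $\mathbb Z[1/q,\mu_q][\Delta_m]$. For $\xi=1$, put $\phi^\sharp=\widehat\Phi_2$. Since $\widehat\Phi_1=\phi^0$, the integral is then the asserted orbital integral. This proves (2).

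The function $\phi^\sharp(x,y)$ vanishes unless $x$ is integral with reduction $\overline x$ of rank $r$, the matrix $\varpi y$ is integral, and its reduction $\overline y$ satisfies $\overline y\,\overline x=0$. In that case $\overline y$ induces a map $k^n/\operatorname{im}\overline x\to k^r$. After choosing bases,
$$\phi^\sharp(x,y)=q^{-2r^2}\sum_{g\in GL_r(k)}\psi_k(\operatorname{tr}\overline yg),$$
where $\psi_k$ is a nontrivial additive character of $k$. The sum is a rational integer.

If $\overline y$ has rank less than $r$, a copy of $k^\times$ acts freely on $GL_r(k)$ and preserves $\overline yg$. The sum is then divisible by $q^2-1$. If $\overline y$ has rank $r$, an element fixing $(x,y)$ acts trivially on $\operatorname{im}\overline x$ and on $k^n/\operatorname{im}\overline x$. Its determinant is therefore $1$ modulo $\varpi$. This proves (3). ∎
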